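\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bV}{\overline{\mathbf{V}}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\overline{\mathfrak{g}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}

\title[A basis theorem in all dimensions]{A basis theorem for oscillator representations and for differential equations in all dimensions}
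\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Ritt--Raudenbush basis theorem and differential elimination hold uniformly in the number of independent variables, for systems that are invariant under linear maps. The same argument proves that the infinite rank oscillator and spinor representations are topologically noetherian. It also gives a short proof of Draisma's theorem on polynomial functors in characteristic zero, with the general linear group replaced by its unitriangular subgroup.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Sam and Snowden \cite{SS} constructed categories of spinor and oscillator representations in infinite rank, modeled on the polynomial representations of $\GL_\infty$. We begin with the finiteness property that motivates this paper. Draisma \cite{Dr} proved that a polynomial representation $M$ of finite length is \emph{topologically noetherian}: the invariant radical ideals of $\Sym(M)$ satisfy the ascending chain condition. This was extended to algebraic representations of the classical groups by Eggermont and Snowden \cite{ES}, to the infinite wedge by Nekrasov \cite{Ne}, and to the half-spin representations by Chiu, Draisma, Eggermont, Seynnaeve and Tairi \cite{CDEST}.

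All of those representations are unions of finite-dimensional representations of finite rank groups. The oscillator representation is not. It is the space $\nabla=\Sym(\bW)$, where $\bW=\bC^\infty$, and it is infinite-dimensional already in rank one. Its symmetric algebra is a classical object: it is the ring of differential polynomials in one unknown function of infinitely many variables $t_1,t_2,\ldots$. With finitely many variables, radical differential ideals satisfy the ascending chain condition, by the Ritt--Raudenbush theorem \cite{Ri,Ko}. With infinitely many they do not, as the equations $\partial_1u=0$, $\partial_2u=0,\ldots$ show.

Our main result is that linear symmetry restores the basis theorem. Let $T$ be a finite direct sum of tensor powers of $\bW$. Then $\cD_T=\Sym(\Sym(\bW)\otimes T)$ is the ring of differential polynomials in finitely many unknown functions and covariant tensor fields. It carries the total derivatives $\partial_i$ and the action of the matrix units $E_{ji}\colon e_i\mapsto e_j$.

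\begin{theorem}\label{thm:pde}
The radical ideals of $\cD_T$ that are stable under all $\partial_i$, and under $E_{ji}$ for $j>i$, satisfy the ascending chain condition.
\end{theorem}

Consider a class of functions that is defined in each dimension by algebraic differential equations and is closed under affine pullback. The theorem implies that \emph{one finite list of equations defines the class in every dimension} (Corollary~\ref{cor:finite}). We also prove a uniform elimination theorem: for such a system in unknowns $(u,w)$, whether one can solve formally for $w$ is decided by finitely many equations in $u$ that do not depend on the dimension (Corollary~\ref{cor:elim}).

The method applies equally to the categories of \cite{SS}, and it gives more than was known for polynomial representations.

\begin{theorem}\label{thm:osc}
Every osc-algebraic or spin-algebraic representation in the sense of \cite{SS} is topologically noetherian.
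\end{theorem}

\begin{theorem}\label{thm:borel}
Let $M$ be a polynomial representation of $\GL_\infty(\bC)$ of finite length. The radical ideals of $\Sym(M)$ stable under the lower unitriangular group satisfy the ascending chain condition.
\end{theorem}

The proofs have two steps. The main observation is that the operators $E_{ji}$ with $j>i$ can be treated like partial derivatives, once the variables are ranked by their weights. Applying such operators to an equation gives equations that are linear in their highest variables, with coefficients taken from a fixed finite set. The first step (Theorems~\ref{thm:basis} and~\ref{thm:lift}) uses this to reduce nonlinear finiteness questions about $\Sym(M)$ to a linear question about $M$. The second step (Proposition~\ref{prop:fock}) answers the linear question with Higman's lemma. We do not use Draisma's theorem or its induction on polynomial functors.

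Several ingredients are borrowed. Rankings, separants and the reduction to prime ideals are due to Ritt and Raudenbush. The use of a symbol module together with generic flatness is familiar from Malgrange's work on involutive systems \cite{Mal}. Le\'on S\'anchez and Sierra \cite{LS} applied differential algebra to radical Poisson ideals in symmetric algebras of graded Lie algebras, and theirs is the closest precedent for our first step. The second step follows the Gr\"obner method of \cite{SSgb}, and uses the Reynolds operator as in \cite{Drk}. Corollary~\ref{cor:chev} is modeled on the Chevalley theorems of Kac \cite{Kac} for differential algebras and of Bik, Draisma, Eggermont and Snowden \cite{BDES} for $\GL$-varieties.

Our results concern radical ideals, and this cannot be avoided in Theorems~\ref{thm:pde} and~\ref{thm:osc} (Remarks~\ref{rmk:osc} and~\ref{rmk:pde}). We do not settle the question of whether every finitely generated twisted commutative algebra is noetherian in characteristic zero, for which see \cite{NSS}.

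\subsection{Background and notation}

Algebras and vector spaces are over $\bC$. The space $\bW$ has basis $e_1,e_2,\ldots$, and its restricted dual $\bW_*$ has basis $e_1^*,e_2^*,\ldots$. We put $\bV=\bW\oplus\bW_*$. A linear operator on a space $M$ is always extended to a derivation of $\Sym(M)$. For the representations of $\mathfrak{osp}(1|2\infty)$ in Theorem~\ref{thm:osc}, we regard $M$ as an ordinary vector space and use only the even part of the superalgebra.

\section{Algebras with derivations}

\subsection{Basic definitions}

Fix a totally ordered abelian group $\Gamma$, a set $\Theta$, and a degree $\delta(\theta)>0$ in $\Gamma$ for each $\theta\in\Theta$. A {\bf $\Theta$-algebra} is a commutative algebra $R$ with a derivation for each $\theta\in\Theta$. No relations among these derivations are assumed. A {\bf $\Theta$-ideal} is an ideal stable under all of them, and a {\bf $\Theta$-prime} is a prime $\Theta$-ideal. For $S\subset R$, let $\langle S\rangle$ be the smallest $\Theta$-ideal containing $S$, and $\{S\}$ the smallest radical one. We call $R$ {\bf topologically noetherian} if its radical $\Theta$-ideals satisfy the ascending chain condition. Equivalently, each of them is $\{S\}$ for a finite set $S$.

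A {\bf $\Theta$-module} is a graded vector space $M=\bigoplus_{\gamma\in\Gamma}M_\gamma$ with a linear operator for each $\theta\in\Theta$, such that:
\begin{itemize}
\item each $M_\gamma$ is finite-dimensional, and the set of $\gamma$ with $M_\gamma\ne0$ is well-ordered;
\item $\theta(M_\gamma)\subset\bigoplus_{\beta\le\gamma+\delta(\theta)}M_\beta$ for all $\theta$ and $\gamma$.
\end{itemize}
The {\bf symbol} $\overline\theta$ is the homogeneous component of $\theta$ of degree $\delta(\theta)$. If $B$ is a commutative algebra, the symbols act $B$-linearly on $B\otimes M$. A {\bf graded submodule} of $B\otimes M$ is a graded $B$-submodule stable under the symbols. Generation of graded submodules refers to both $B$ and the symbols.

\begin{definition}\label{def:gn}
A $\Theta$-module $M$ is {\bf generically noetherian} if the following holds. For every domain $B$ and every graded submodule $N\subset B\otimes M$, there is a nonzero $h\in B$ such that $N[1/h]$ is finitely generated and each $(B[1/h]\otimes M_\gamma)/N_\gamma[1/h]$ is a projective $B[1/h]$-module.
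\end{definition}

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item[(a)] Suppose $M=M'\oplus M''$, where the summands are graded, stable under the symbols, and generically noetherian. Then $M$ is generically noetherian.
\item[(b)] If $\Sym(M)$ is topologically noetherian, so is $\Sym(M')$ for every subquotient $M'$ of $M$ as a vector space with operators.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $h$ that works for both $N\cap(B\otimes M')$ and the image of $N$ in $B\otimes M''$. Finite generation and projectivity are preserved by extensions.

(b) Quotients are clear. If $M'\subset M$, then $\Sym(M)$ is a polynomial ring over $\Sym(M')$. So extension of ideals is injective and preserves radical $\Theta$-ideals.
\end{proof}

The next lemma is standard in differential algebra; compare \cite[Chapter 0]{Ko} and \cite[\S2]{LS}.

\begin{lemma}\label{lem:ritt}
Let $R$ be a $\Theta$-algebra.
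\begin{enumerate}
\item[(a)] A prime minimal over a $\Theta$-ideal is a $\Theta$-prime. Hence $\{S\}$ is the radical of $\langle S\rangle$.
\item[(b)] $\{S\}\{S'\}\subset\{SS'\}$ for all $S,S'\subset R$.
\item[(c)] Suppose that for every $\Theta$-prime $P$ there are a finite set $\Sigma\subset P$ and $h\notin P$ with $hP\subset\{\Sigma\}$. Then $R$ is topologically noetherian.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P$ be minimal over the $\Theta$-ideal $I$. The kernel of the ring map $\exp(t\theta)\colon R\to(R/P)[[t]]$ is a $\theta$-stable prime between $I$ and $P$. So it equals $P$.

(b) By (a), $\{SS'\}$ is an intersection of $\Theta$-primes. Each of these contains $S$ or $S'$.

(c) Suppose not. By Zorn's lemma there is a radical $\Theta$-ideal $P$ maximal among those not of the form $\{S\}$ with $S$ finite. For each $a\notin P$ we then have $\{P,a\}=\{\Sigma_a,a\}$ for a finite $\Sigma_a\subset P$. If $a,b\notin P$ and $ab\in P$, then (b) gives $P^2\subset\{\Sigma_a,\Sigma_b,ab\}\subset P$. This forces $P=\{\Sigma_a,\Sigma_b,ab\}$, a contradiction. Thus $P$ is prime. With $\Sigma$ and $h$ as in the hypothesis, (b) gives
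\[
P^2\subset P\cdot\{\Sigma_h,h\}\subset\{\Sigma_h,hP\}\subset\{\Sigma_h,\Sigma\}\subset P,
\]
which is again a contradiction.
\end{proof}

\subsection{The basis theorem and Chevalley's theorem}

Let $A$ be a $\Theta$-algebra, let $M$ be a generically noetherian $\Theta$-module, and put $R=A\otimes\Sym(M)$.

\begin{theorem}\label{thm:basis}
If $A$ is topologically noetherian, then so is $R$.
\end{theorem}

\begin{theorem}\label{thm:lift}
Let $P$ be a $\Theta$-prime of $R$, let $Q=P\cap A$, and let $g\in R\setminus P$. There is $a\in A\setminus Q$ such that every prime $Q'\supset Q$ of $A$ with $a\notin Q'$ is the contraction of a prime $P'\supset P$ with $g\notin P'$. If $Q'$ is a $\Theta$-prime, then $P'$ can be taken to be a $\Theta$-prime.
\end{theorem}

Both theorems are proved in \S\ref{sec:primes}. Let $\Spec_\Theta(R)$ be the set of $\Theta$-primes with the Zariski topology. By Lemma~\ref{lem:ritt}, its closed sets $V(I)$ correspond to radical $\Theta$-ideals, and its irreducible closed sets to $\Theta$-primes.

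\begin{corollary}\label{cor:chev}
If $A$ is topologically noetherian, then $\Spec_\Theta(R)\to\Spec_\Theta(A)$ takes constructible sets to constructible sets.
\end{corollary}

\begin{proof}
Both spaces are noetherian, and it suffices to treat the image $Z$ of a set $V(I)\setminus V(g)$. By the usual criterion \cite[(6.C)]{Mat}, we must show that if $Z\cap V(Q)$ is dense in an irreducible closed set $V(Q)$, then it contains a nonempty open subset of $V(Q)$. The set $V(I+QR)\setminus V(g)$ is a finite union of sets $V(P)\setminus V(g)$, with $P$ a $\Theta$-prime not containing $g$. Density forces $P\cap A=Q$ for one of these $P$. Now apply Theorem~\ref{thm:lift}.
\end{proof}

\section{Fock spaces}

\subsection{Basic definitions}

In this section and the next, $\Gamma=\bigoplus_{i\ge1}\mathbf{Z}\epsilon_i$. An element is positive when its last nonzero coordinate is positive. Thus $\epsilon_i>0$, and $\epsilon_j-\epsilon_i>0$ for $j>i$. The elements with nonnegative coordinates are well-ordered. We give both $e_i$ and $e_i^*$ degree $\epsilon_i$.

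Let $H$ be a reductive group, possibly disconnected, and let $U$ and $\sigma$ be finite-dimensional representations of $H$. Let $\cA$ be the symmetric or the exterior algebra on $\bW\otimes U$. Let $T=V_1\otimes\cdots\otimes V_n$, where each $V_k$ is $\bW$ or $\bW_*$. Put
\[
\widetilde M=\cA\otimes\sigma\otimes T,\qquad M=\widetilde M^H.
\]
These are $\Gamma$-graded with finite-dimensional pieces. For $j>i$, let $L_{ji}$ be the operator on $\bV$ sending $e_i$ to $e_j$, and $L'_{ji}$ the one sending $e_i^*$ to $e_j^*$. Each kills all other basis vectors. They act on $\widetilde M$ and $M$ by the Leibniz rule.

\subsection{The linear theorem}

\begin{proposition}\label{prop:fock}
Suppose $M$ is a $\Theta$-module with this grading. Suppose that the unital algebra generated by its symbols contains $L_{ji}+L'_{ji}$ for all $j>i$, and contains multiplication by every element of $\cA^H$. Then $M$ is generically noetherian.
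\end{proposition}

\begin{proof}
Let $\mathrm{Inc}$ be the monoid of strictly increasing maps $\pi$ of the positive integers. It acts on $\widetilde M$ and $M$ by changing each index $i$ to $\pi(i)$. On a homogeneous element in which the index $i$ occurs $c$ times, $(L_{ji}+L'_{ji})^c/c!$ replaces $i$ by $j$ throughout. Moving the indices one at a time, starting with the largest, we see that every graded submodule is stable under $\mathrm{Inc}$.

We first prove the conclusion of Definition~\ref{def:gn} for a graded $B$-submodule $\widetilde N\subset B\otimes\widetilde M$ stable under $\mathrm{Inc}$ and $\cA$, with generation referring to these operations. Fix bases of $U$ and $\sigma$. A \emph{monomial} of $\widetilde M$ is a product of a monomial of $\cA$, a basis vector of $\sigma$, and a basis tensor of $T$ with indices $(i_1,\ldots,i_n)$.

Order monomials first by the basis vector of $\sigma$, then lexicographically by $(i_1,\ldots,i_n)$, and then lexicographically by the exponents in $\cA$. Here the variables $e_i\otimes u_k$ are ordered by $(i,k)$. The action of $\mathrm{Inc}$ preserves this order. So does multiplication by a variable, whenever both products are nonzero.

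Write $m\preceq m'$ if $m'=\pm a\,\pi(m)$ for some $\pi\in\mathrm{Inc}$ and some monomial $a\in\cA$. This is a well-quasi-order. To see this, encode $m$ by a finite word whose $i$th letter consists of the exponent vector of the variables $e_i\otimes u_k$ and the set $\{k\mid i_k=i\}$. Compare letters coordinatewise in the first entry and by equality in the second. The letters are well-quasi-ordered by Dickson's lemma, so the words are well-quasi-ordered under embedding by Higman's lemma \cite{Hi}. If $m$ and $m'$ have the same basis vector of $\sigma$, an embedding of their words gives $m\preceq m'$.

The leading monomials of nonzero homogeneous elements of $\widetilde N$ form an upper set for $\preceq$. This set is therefore generated by the leading monomials of finitely many homogeneous $g_1,\ldots,g_r\in\widetilde N$. Let $h$ be the product of their leading coefficients. Every monomial in the upper set is the leading monomial of some $a\,\pi(g_k)$, whose leading coefficient is a unit in $B[1/h]$.

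Call the remaining monomials standard. By triangularity, the $a\,\pi(g_k)$ and the standard monomials together span $B[1/h]\otimes\widetilde M$. No nonzero combination of standard monomials lies in $\widetilde N[1/h]$. Hence the $g_k$ generate $\widetilde N[1/h]$, and the quotient is free on the standard monomials.

Now let $N\subset B\otimes M$ be a graded submodule, and apply this to $\widetilde N=\cA N$. We may take finitely many generators of $\widetilde N[1/h]$ inside $N$. The Reynolds operator $\rho$ satisfies $\rho(ax)=\rho(a)x$ for $a\in\cA$ and $x\in N$. Therefore $\rho(\widetilde N)=N$, and the chosen elements generate $N[1/h]$ under $\mathrm{Inc}$ and $\cA^H$. Finally, $\rho$ exhibits $(B\otimes M)/N$ as a graded direct summand of $(B\otimes\widetilde M)/\widetilde N$. So it is projective after inverting $h$.
\end{proof}

\subsection{Polynomial representations and differential polynomials}

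\begin{proof}[Proof of Theorem~\ref{thm:borel}]
Take $\Theta=\{E_{ji}\mid j>i\}$, with $\delta(E_{ji})=\epsilon_j-\epsilon_i$. On $\bW^{\otimes n}$ we have $E_{ji}=L_{ji}$ and $L'_{ji}=0$. By Proposition~\ref{prop:fock} with $U=0$, and Lemma~\ref{lem:closure}(a), a finite sum of tensor powers of $\bW$ is generically noetherian. Theorem~\ref{thm:basis} and Lemma~\ref{lem:closure}(b) show that $\Sym(M)$ is topologically noetherian. An ideal stable under the operators $\exp(tE_{ji})$ is stable under $E_{ji}$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pde}]
Add to the previous $\Theta$ the operators $\partial_i$, of degree $\epsilon_i$. They act on $\Sym(\bW)\otimes T$ as multiplication by $e_i$. Apply Proposition~\ref{prop:fock} with $H$ trivial and $U=\bC$, followed by Lemma~\ref{lem:closure}(a) and Theorem~\ref{thm:basis}.
\end{proof}

\subsection{Oscillator and spinor representations}

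Let $(\fg,F)$ be either $(\mathfrak{sp}(\bV),\nabla)$ or $(\mathfrak{so}(\bV),\Delta)$, where $\Delta=\bigwedge\bW$. Then $F^{\otimes k}$ is the symmetric, respectively exterior, algebra $\cA$ on $\bW\otimes\bC^k$.

We use two classical facts \cite{Ho}. The action of $\fg$ on $\cA$ commutes with $H=\mathbf{O}(k)$. The algebra $\cA^H$ is generated by the quadrics
\[
q_{ij}=\sum_{a=1}^k(e_i\otimes u_a)(e_j\otimes u_a),
\]
where the $u_a$ form an orthonormal basis. Multiplication by $q_{ij}$ is the action of an element $x_{ij}\in\fg$, called $x_{e_i,e_j}$ in \cite{SS}.

\begin{theorem}\label{thm:fock}
Let $M$ be a subquotient of a finite direct sum of $\mathbf{O}(k)$-isotypic components of modules $F^{\otimes k}\otimes\bV^{\otimes n}$, where $k$ and $n$ may vary. Then the $\fg$-stable radical ideals of $\Sym(M)$ satisfy the ascending chain condition. This applies in particular to every finitely generated submodule of $F^{\otimes k}\otimes\bV^{\otimes n}$.
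\end{theorem}

\begin{proof}
Let $\Theta\subset\fg$ consist of the $x_{ij}$, of degree $\epsilon_i+\epsilon_j$, and of both $E_{ji}$ and $E_{ij}$ for $j>i$, each of degree $\epsilon_j-\epsilon_i$. We compute the symbols on $(\cA\otimes\sigma)^H\otimes\bV^{\otimes n}$.

The operator $E_{ji}$ sends $e_i$ to $e_j$ and $e_j^*$ to $-e_i^*$. The second part lowers the degree, so the symbol is $L_{ji}$. In the same way, the symbol of $E_{ij}$ is $-L'_{ji}$. On $\bV$, the operator $x_{ij}$ sends $e_i^*$ and $e_j^*$ to multiples of $e_j$ and $e_i$. This changes the degree by less than $\epsilon_i+\epsilon_j$, so its symbol is multiplication by $q_{ij}$.

These symbols preserve the decomposition of $\bV^{\otimes n}$ into products of copies of $\bW$ and $\bW_*$. Proposition~\ref{prop:fock} applies to each summand. The first assertion now follows from Lemma~\ref{lem:closure} and Theorem~\ref{thm:basis}. For the second, a finite set of vectors lies in finitely many isotypic components, and these are $\fg$-stable.
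\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
The representations in question are defined for $\fg$, and for the larger algebras $\mathfrak{osp}(1|2\infty)$ and $\mathfrak{so}(2\infty+1)$. In every case the restriction to $\fg$ is a subquotient of a finite sum of modules $F\otimes\bV^{\otimes n}$. Each of these has only two isotypic components for $\mathbf{O}(1)$, so Theorem~\ref{thm:fock} applies.
\end{proof}

\begin{remark}\label{rmk:osc}
The $\fg$-module $\Sym^2(F)\subset F^{\otimes2}$ meets infinitely many $\mathbf{O}(2)$-isotypic components, and is the direct sum of these intersections. The partial sums generate a strictly ascending chain of $\fg$-stable ideals in $\Sym(F)$. So the word ``radical'' cannot be dropped.
\end{remark}

\section{Differential equations}

\subsection{Basic definitions}

In this section $\Theta$ consists of all $\partial_i$ and all $E_{ji}$. For $j\le i$, the operator $E_{ji}$ does not raise degrees on $\Sym(\bW)\otimes T$. We assign it degree $\epsilon_1$, so that its symbol is zero. Proposition~\ref{prop:fock} still applies.

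Write $T=\bigoplus_a\bW^{\otimes n_a}$. A {\bf field of type $T$} on a connected open set $\Omega\subset\bC^n$ is a tuple $u=(u_a)$ of holomorphic covariant tensor fields of orders $n_a$. Functions are the case $n_a=0$. Let $v_1,v_2,\ldots$ be vectors, each consisting of $n$ indeterminates. Define a homomorphism
\[
\ev_u\colon\cD_T\to\mathcal{O}(\Omega)[v_1,v_2,\ldots]
\]
by sending the element $e_{j_1}\cdots e_{j_p}\otimes e_{i_1}\otimes\cdots\otimes e_{i_{n_a}}$ of the $a$th summand to
\[
(\partial_{v_{j_1}}\cdots\partial_{v_{j_p}}u_a)(v_{i_1},\ldots,v_{i_{n_a}}).
\]
This map carries $\partial_i$ to the directional derivative $\partial_{v_i}$, and $E_{ji}$ to $\sum_kv_{jk}\,\partial/\partial v_{ik}$. Its kernel $P_u$ is therefore a $\Theta$-prime.

We say that $u$ satisfies $f$ {\bf universally} if $f\in P_u$. If $f$ involves only the indices $1,\ldots,m$, this says that the pullback of $u$ along every affine map $\bC^m\to\bC^n$ solves the equation $f=0$. The same definitions apply to formal fields at a point. Replacing $u$ by its Taylor series does not change $P_u$.

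\subsection{Finiteness in all dimensions}

\begin{corollary}\label{cor:finite}
For each $n$, let $S_n$ be a set of differential polynomials in $n$ independent variables, and let $\cC_n$ be the class of its holomorphic solutions. Suppose that pullback along every affine map $\bC^m\to\bC^n$ takes $\cC_n$ into $\cC_m$. Then there is a finite set $\Sigma\subset\bigcup_nS_n$ such that, for every $n$, a field lies in $\cC_n$ if and only if it satisfies $\Sigma$ universally.

In particular, there is $n_0$ such that a field lies in $\cC_n$ if and only if all its affine pullbacks to $\bC^{n_0}$ lie in $\cC_{n_0}$.
\end{corollary}

\begin{proof}
Put $S=\bigcup_nS_n$. By hypothesis, $u\in\cC_n$ if and only if $S\subset P_u$. By Theorem~\ref{thm:pde}, $\{S\}=\{\Sigma\}$ for some finite $\Sigma\subset S$. Since $P_u$ is a $\Theta$-prime, it contains $S$ exactly when it contains $\Sigma$. For the last statement, take $n_0$ with $\Sigma\subset S_1\cup\cdots\cup S_{n_0}$.
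\end{proof}

\begin{remark}\label{rmk:pde}
Theorem~\ref{thm:pde} fails in two natural variants, already for one unknown function.

(a) It fails for ideals that are not radical. Passing to sums and differences of the two sets of variables identifies the space of quadratic differential polynomials with
\[
\bigoplus_{k\ge0}\Sym(\bW)\otimes\Sym^{2k}(\bW),
\]
where the $\partial_i$ act on the first factor. Each summand is $\Theta$-stable, so the partial sums generate a strictly ascending chain.

(b) It fails if triangular symmetry is replaced by permutation symmetry. For $n\ge2$, let $I_n$ be the ideal of differential polynomials vanishing on all functions $\sum_{ij\in G}t_it_j$, where $G$ is a finite simple graph with no cycle of length at most $n$. These ideals are radical, differential and symmetric, and they increase with $n$. Writing $u_{ij}=\partial_i\partial_ju$, the product $u_{12}u_{23}\cdots u_{n+1,1}$ lies in $I_{n+1}$ but not in $I_n$.
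\end{remark}

\subsection{Elimination}

Let $S\subset\cD_{T\oplus T'}$ be any set, and let $u$ be a field of type $T$ on $\Omega\subset\bC^n$. We say $S$ is {\bf solvable over $u$ at $p\in\Omega$} if there is a formal field $w$ of type $T'$ at $p$ such that $(u,w)$ satisfies $S$ universally.

\begin{corollary}\label{cor:elim}
There are $g_1,\ldots,g_r\in\cD_T$, depending only on $S$, with the following property. For all $n$, $\Omega$ and $u$, whether $S$ is solvable over $u$ at some point depends only on which of the $g_i$ are satisfied universally by $u$. If $S$ is solvable over $u$ at one point, then it is solvable at every point outside a proper analytic subset of $\Omega$.
\end{corollary}

\begin{proof}
Let $Z\subset\Spec_\Theta(\cD_T)$ be the image of $V(S)$. By Corollary~\ref{cor:chev} and Theorem~\ref{thm:pde}, $Z$ is a Boolean combination of finitely many sets $V(g_i)$. If $w$ is a formal solution at some point, then $P_{(u,w)}$ contains $S$ and contracts to $P_u$. Hence $P_u\in Z$.

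Conversely, let $P\supset S$ be a $\Theta$-prime contracting to $P_u$. Let $a\notin P_u$ be given by Theorem~\ref{thm:lift} with $g=1$. Then $\ev_u(a)$ is a nonzero polynomial in $v_1,\ldots,v_N$ with holomorphic coefficients, for some $N\ge n$. Take any $p$ at which these coefficients do not all vanish. Choose values of $v_1,\ldots,v_N$ that span $\bC^n$ and do not annihilate $\ev_u(a)$ at $p$, and put $v_i=0$ for $i>N$. Let $\lambda\colon\bC^\infty\to\bC^n$ send the $i$th basis vector to $v_i$.

Complex points of $\Spec\cD_T$ are the same as formal fields at the origin of $\bC^\infty$. The pullback of $u$ along $p+\lambda$ is such a point. It kills $P_u$ and does not kill $a$. By Theorem~\ref{thm:lift}, the fiber of $\Spec(\cD_{T\oplus T'}/P)$ over it is nonempty. This fiber is the spectrum of a countably generated $\bC$-algebra, so it has a complex point $\eta$.

Choose a linear map $s\colon\bC^n\to\bC^N$ with $\lambda s=\mathrm{id}$. Then $s^*\eta$ has the form $(u,w)$, for a formal field $w$ at $p$. We claim that $(u,w)$ satisfies $P$ universally.

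For each $m$, the elements of $P$ involving only indices $\le m$ form a $\mathfrak{gl}_m$-stable subspace of a polynomial representation. They are therefore stable under all endomorphisms of $\bC^m$. It follows that $(s\mu)^*\eta$ kills $P$ for every linear map $\mu\colon\bC^\infty\to\bC^n$. In other words, $\ev_{(u,w)}(f)$ vanishes at $p$ for every $f\in P$. Apply this to the elements $\partial_{j_1}\cdots\partial_{j_k}f$, with indices $j_1,\ldots,j_k$ not occurring in $f$. We find that all derivatives of $\ev_{(u,w)}(f)$ vanish at $p$, which proves the claim.

Thus $S$ is solvable over $u$ at some point if and only if $P_u\in Z$, and in that case it is solvable outside a proper analytic subset.
\end{proof}

\begin{example}
Fix $r$ and $e$. Take unknown functions $w=(p_1,\ldots,p_r,c_1,\ldots,c_r)$. Let $S$ say that the derivatives of order $e+1$ of each $p_i$ vanish, and that $\partial_1u=\sum_ic_i\,\partial_1p_i$. Imposed universally, the last equation reads $du=\sum_ic_i\,dp_i$.

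So $S$ is solvable over $u$ at some point exactly when, on some nonempty open set, $u$ is a holomorphic function of $r$ polynomials of degree at most $e$. By Corollary~\ref{cor:elim}, this property is decided by finitely many differential equations in $u$, independently of the number of variables.
\end{example}

\section{The structure of prime ideals}\label{sec:primes}

It remains to prove Theorems~\ref{thm:basis} and~\ref{thm:lift}. We return to arbitrary $\Gamma$ and $\Theta$.

\subsection{Preliminaries}

Let $P$ be a $\Theta$-prime of $R=A\otimes\Sym(M)$. Replacing $A$ by $A/(P\cap A)$, we assume that $A$ is a domain and $P\cap A=0$. Put $D=R/P$ and $K=\Frac(D)$.

Let $R_{\le\gamma}$ be the $A$-subalgebra generated by the $M_\beta$ with $\beta\le\gamma$. Let $P_{\le\gamma}=P\cap R_{\le\gamma}$, and let $D_{\le\gamma}$ be the image of $R_{\le\gamma}$ in $D$. Define $R_{<\gamma}$, $P_{<\gamma}$ and $D_{<\gamma}$ similarly. We write $C[M_\gamma]$ for $C\otimes\Sym(M_\gamma)$.

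For $f\in R_{\le\gamma}$, put
\[
d_\gamma f=\sum_x\frac{\partial f}{\partial x}\otimes x\ \in D_{\le\gamma}\otimes M_\gamma,
\]
where $x$ runs over a basis of $M_\gamma$. Let $N_\gamma\subset K\otimes M_\gamma$ be the $K$-span of $d_\gamma(P_{\le\gamma})$, and put $N=\bigoplus_\gamma N_\gamma$.

\begin{lemma}\label{lem:lead}
Let $f\in R_{\le\gamma}$. Let $w$ be a nonempty word in $\Theta$ of total degree $\delta$, and let $\overline w$ be the corresponding product of symbols. Then
\[
wf\equiv\sum_x\frac{\partial f}{\partial x}\,\overline w(x)\pmod{R_{<\gamma+\delta}},
\]
where $x$ runs over a basis of $M_\gamma$. In particular, $N$ is a graded submodule of $K\otimes M$.
\end{lemma}

\begin{proof}
Suppose first that $w=\theta$, and expand $\theta f$ by the Leibniz rule. Since $\delta>0$, we have $R_{\le\gamma}\subset R_{<\gamma+\delta}$. So the terms in which $\theta$ acts on $A$, or on a variable of degree less than $\gamma$, lie in $R_{<\gamma+\delta}$. For $x\in M_\gamma$, the difference $\theta x-\overline\theta x$ lies there as well. This proves the formula for $\theta$. The general case follows by induction on the length of $w$. The formula shows that $d_{\gamma+\delta}(wf)=\overline w(d_\gamma f)$, which gives the last assertion.
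\end{proof}

Since $M$ is generically noetherian, $N$ is finitely generated. Choose generators of the form $d_\gamma f$, with $f$ in a finite set $\Sigma\subset P$. Call their degrees $\gamma_1<\cdots<\gamma_r$ {\bf exceptional}.

Let $N^{(i)}\subset D_{\le\gamma_i}\otimes M$ be the graded submodule generated by those chosen generators that have degree at most $\gamma_i$. Let $h_i\in D_{\le\gamma_i}$ be the element provided by Definition~\ref{def:gn} for $N^{(i)}$. We interpret $D_{\le\gamma_0}$ as $A$, and put $N^{(0)}=0$ and $h_0=1$.

\begin{proposition}\label{prop:tower}
Let $\gamma$ be a degree that is not exceptional, and let $i$ be the number of exceptional degrees less than $\gamma$. Put $C=D_{<\gamma}[1/h_i]$, and let $\fp$ be the kernel of $C[M_\gamma]\to D_{\le\gamma}[1/h_i]$. Then:
\begin{enumerate}
\item[(a)] $\fp$ is generated by the image of $\langle\Sigma\rangle\cap R_{\le\gamma}$;
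\item[(b)] $D_{\le\gamma}[1/h_i]$ is the symmetric algebra over $C$ of a finitely generated projective module.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L\subset C\otimes M_\gamma$ be the $C$-span of $N^{(i)}_\gamma$. The quotient $Y=(C\otimes M_\gamma)/L$ is a base change of a projective module. So it is projective, and $L$ is a direct summand. Since symbols raise degrees, $L$ spans $N_\gamma$ over $K$.

Because $\gamma$ is not exceptional, $L$ is spanned by elements $\ell_\alpha=\overline w(d_{\gamma_j}f)$ with $f\in\Sigma$, $j\le i$ and $w$ nonempty. By Lemma~\ref{lem:lead}, the image of $wf$ in $C[M_\gamma]$ is $\ell_\alpha+c_\alpha$ for some $c_\alpha\in C$. Let $J\subset\fp$ be the ideal generated by these images.

If $\sum b_\alpha\ell_\alpha=0$ with $b_\alpha\in C$, then $\sum b_\alpha c_\alpha\in\fp\cap C=0$. Thus $\ell_\alpha\mapsto c_\alpha$ defines a linear form on $L$. Extend it to a linear form $c$ on $C\otimes M_\gamma$. The automorphism $x\mapsto x+c(x)$ of $C[M_\gamma]$ carries the ideal generated by $L$ to $J$. Hence $C[M_\gamma]/J\cong\Sym_C(Y)$, and it remains to prove $\fp=J$.

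Let $F=\Frac(C)$, and let $y_1,\ldots,y_s$ be a basis for a complement to $F\otimes_CL$ in $F\otimes M_\gamma$. Then $F[M_\gamma]/JF[M_\gamma]=F[y_1,\ldots,y_s]$. Suppose $\fp\ne J$. Since $\Sym_C(Y)$ is torsion-free, $\fp F[M_\gamma]$ contains a nonzero polynomial $\varphi(y_1,\ldots,y_s)$. Choose one of least degree. It is not constant, so some $\partial\varphi/\partial y_k$ is a nonzero polynomial of smaller degree. This derivative therefore has nonzero image in $K$.

Clearing denominators and lifting, we obtain $f\in P_{\le\gamma}$ such that $d_\gamma f$ is a nonzero multiple of $\sum_k(\partial\varphi/\partial y_k)\otimes y_k$. This is a nonzero element of $N_\gamma$ lying in the $K$-span of the $y_k$. That is impossible, since $N_\gamma$ is the $K$-span of $L$.
\end{proof}

The exceptional degrees are handled by ordinary division.

\begin{lemma}\label{lem:division}
Let $C$ be a domain, and let $\fp\subset C[x_1,\ldots,x_s]$ be a prime with $\fp\cap C=0$. There are a finitely generated ideal $J\subset\fp$ and an element $h\notin\fp$ such that $\fp[1/h]=J[1/h]$.
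\end{lemma}

\begin{proof}
Put $\fp_k=\fp\cap C[x_1,\ldots,x_k]$. Whenever $\fp_k\ne\fp_{k-1}[x_k]$, choose $\varphi_k\in\fp_k\setminus\fp_{k-1}[x_k]$ of least degree in $x_k$. Its leading coefficient $a_k$ is not in $\fp$, by minimality. Division by $\varphi_k$ shows that $\varphi_k$ and $\fp_{k-1}$ generate $\fp_k$ after $a_k$ is inverted. Take $J$ to be generated by the $\varphi_k$, and take $h=\prod a_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:basis}}

We verify the hypothesis of Lemma~\ref{lem:ritt}(c). The original ideal $P\cap A$ is $\{\Sigma_0\}$ for a finite set $\Sigma_0$, so we may make the reduction to $P\cap A=0$ as above.

For each exceptional degree $\gamma$, apply Lemma~\ref{lem:division} to the kernel of $D_{<\gamma}[M_\gamma]\to D_{\le\gamma}$, and add lifts of the generators of $J$ to $\Sigma$. Let $h\in R\setminus P$ be the product of lifts of the resulting $r$ denominators and of $h_1,\ldots,h_r$.

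The kernel of $R_{\le\gamma}\to D_{<\gamma}[M_\gamma]$ is generated by $P_{<\gamma}$. So Proposition~\ref{prop:tower}(a) and Lemma~\ref{lem:division} give
\[
P_{\le\gamma}\subset\big(\langle\Sigma\rangle+P_{<\gamma}R\big)[1/h]
\]
for every $\gamma$. Each nonzero element of $P_{<\gamma}$ lies in $P_{\le\beta}$ for some $\beta<\gamma$ with $M_\beta\ne0$. These degrees are well-ordered, so transfinite induction gives $P\subset\langle\Sigma\rangle[1/h]$. Hence $hP\subset\{\Sigma\}$. \qed

\subsection{Proof of Theorem~\ref{thm:lift}}

Say that an extension of domains $C\subset C'$ is {\bf good} if, for each nonzero $g\in C'$, there is a nonzero $a\in C$ such that every prime of $C$ not containing $a$ is the contraction of a prime of $C'$ not containing $g$. We must show that $A\subset D$ is good.

A composite of good extensions is good. Finitely generated extensions are good by \cite[Proposition 5.23]{AM}, and this covers each $D_{<\gamma_i}\subset D_{\le\gamma_i}$. It remains to treat $D_{\le\gamma_i}\subset D_{<\gamma_{i+1}}$ for $0\le i\le r$, where $D_{<\gamma_{r+1}}$ means $D$. We may invert $h_i$. Call the resulting extension $C\subset C'$.

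By Proposition~\ref{prop:tower}(b), $C'$ is built from $C$ by a well-ordered tower. Each step takes the symmetric algebra of a projective module, and unions are taken at limit stages. Each step thus adds a direct summand that is projective over the preceding ring. By transfinite induction, $C'$ is a projective $C$-module.

Let $\fq$ be a prime of $C$, with residue field $\kappa$. Then $\kappa\otimes_CC'$ is built from $\kappa$ by a tower of the same kind, so it is a domain.

Given $g\ne0$ in $C'$, projectivity provides a $C$-linear map $\lambda\colon C'\to C$ with $a=\lambda(g)\ne0$. If $a\notin\fq$, then $g$ has nonzero image in $\kappa\otimes_CC'$. The kernel of $C'\to\kappa\otimes_CC'$ is then a prime that lies over $\fq$ and does not contain $g$. So $C\subset C'$ is good, and hence so is $A\subset D$.

Finally, suppose $Q'$ is a $\Theta$-prime, and let $P'$ be a prime as just constructed. Replace $P'$ by a prime contained in it and minimal over the $\Theta$-ideal $P+Q'R$. The new prime still contracts to $Q'$ and does not contain $g$. It is a $\Theta$-prime by Lemma~\ref{lem:ritt}(a). \qed

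\end{document}
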